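\documentclass[a4paper]{amsproc}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemma}[theo]{Lemma}
\newtheorem{proposition}[theo]{Proposition}
\newtheorem*{theoremA}{Theorem A}
\newtheorem*{theoremB}{Theorem B}
\newtheorem*{corollaryC}{Corollary C}
\theoremstyle{remark}
\newtheorem*{remm}{Remark}

\newcommand{\Z}{\mathbf{Z}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\Zb}{\overline{\Z}_{p}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Om}{\boldsymbol{\Omega}}
\newcommand{\Sel}{\mathrm{Sel}_{p}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Nm}{\mathrm{Nm}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\ks}{\mathrm{ks}}
\newcommand{\ind}{\mathrm{ind}}
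\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fp}{\mathfrak{p}}

\begin{document}

\title{Selmer ranks over Hilbert class fields at a ramified prime}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $E/\Q$ be an elliptic curve of any rank, let $K$ be an imaginary quadratic field of odd discriminant $D$ satisfying the Heegner hypothesis, and let $H$ be its Hilbert class field. Suppose that a large prime $p\geq|D|^{2/3}$ divides $D$. We prove that the $p$-Selmer rank of $E/H$ is at most an absolute constant times $[H:K]$, unless $K$ has a Siegel zero. Thus the $p$-Selmer ranks of the class group twists of $E$ are bounded on average, uniformly in $p$. No non-vanishing of Heegner points is assumed, and $p$ may be supersingular. The proof rests on a reciprocity law at the ramified prime, relating twisted Heegner classes to CM values of the modular form of $E$.
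\end{abstract}

\maketitle

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$ of conductor $N$. For a number field $F$ and a prime $p$, the $p$-Selmer group sits in an exact sequence
\[
0\longrightarrow E(F)/pE(F)\longrightarrow\Sel(E/F)\longrightarrow\sha(E/F)[p]\longrightarrow0 .
\]
The conjectural finiteness of $\sha(E/F)$ would imply that the dimension of $\Sel(E/F)$ is bounded independently of $p$. Coates, Liang and Sujatha \cite{CLS1} drew attention to the problem of bounding it unconditionally. They recall that over a global function field the work of Artin and Tate bounds the corank of the $p$-primary part of $\sha$ independently of $p$. Over $\Q$, they prove in \cite{CLS2} that this corank is at most $(1/2+\varepsilon)p$ when $E$ has complex multiplication and $p$ is large and ordinary, and they leave the supersingular primes open. For a general curve, descent over $F(E[p])$ and the usual estimate for class numbers lose a power of $p$. The recent bounds for cyclotomic $\lambda$-invariants \cite{PT} have the shape $\exp(p^{b})$.

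In this paper we remove the dependence on $p$ over Hilbert class fields in which $p$ ramifies.

\subsection{A bound linear in the degree}
Call an imaginary quadratic field $K$ \emph{admissible for $(E,p)$} if every prime factor of $N$ splits in $K$, and the discriminant of $K$ is odd and of the form
\[
D=-pd,\qquad 1\leq d\leq p^{1/2}.
\]
Write $H$ for the Hilbert class field of $K$, $h=[H:K]$ for its class number and $\epsilon_{K}$ for its quadratic character. Set $\mathscr{L}_{K}:=L'(\epsilon_{K},1)/L(\epsilon_{K},1)$.

\begin{theoremA}
There is a constant $p_{0}(E)$ such that, for every prime $p\geq p_{0}(E)$ and every field $K$ admissible for $(E,p)$,
\[
\dim_{\F_{p}}\Sel(E/H)\leq\Big(60+\frac{8\,\mathscr{L}_{K}}{\log p}\Big)\cdot h .
\]
\end{theoremA}

Say that $K$ is \emph{exceptional} if $L(\epsilon_{K},s)$ has a real zero larger than $1-c_{0}/\log|D|$. Here $c_{0}>0$ is a small absolute constant. By Landau's theorem it can be chosen so that each exceptional $|D|$ exceeds the square of the preceding one \cite[Section 11.2]{MoV}.

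\begin{theoremB}
There is an absolute constant $C$ with the following properties. Let $p$ and $K$ be as in Theorem A.

$1.$ If $K$ is not exceptional, then
\[
\mathrm{rank}\,E(H)+\dim_{\F_{p}}\sha(E/H)[p]\leq C\cdot h .
\]
In particular, for at least half of the characters $\eta:\Gal(H/K)\to\overline{\F}_{p}^{\ast}$, the $\eta$-eigenspace of $\Sel(E/H)\otimes\overline{\F}_{p}$ has dimension at most $2C$.

$2.$ In all cases $\dim_{\F_{p}}\Sel(E/H)\leq C\cdot|D|^{1/2}\log|D|$.
\end{theoremB}

\begin{remm}
$1.$ For every complex character $\eta$ of $\Gal(H/K)$, the functional equation of $L(E/K,\eta,s)$ has sign $-1$. The conjecture of Birch and Swinnerton-Dyer then predicts that $E(H)$ has rank at least $h$, so only the constant in Part 1 can be expected to improve.

$2.$ Kolyvagin's method controls the $\eta$-part of the Selmer group when the $\eta$-component of the Heegner point is non-zero \cite{BD}. Many components are known to be non-zero \cite{MiV}, \cite{BT}, but some may vanish: the trivial one does as soon as $E(\Q)$ has rank at least two. Theorem A covers all the components.

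$3.$ The constant $p_{0}(E)$ depends on Siegel's lower bound for $h$. We have not tried to optimise the numerical constants.
\end{remm}

\subsection{The Selmer group over $\Q$}
For every large $p$ there is an admissible field with $d$ bounded in terms of $N$. Retaining only the trivial character gives the following consequence.

\begin{corollaryC}
There is a constant $c(E)$ such that, for every prime $p$,
\[
\dim_{\F_{p}}\Sel(E/\Q)\leq c(E)\cdot p^{1/2}\log p .
\]
\end{corollaryC}

This includes the supersingular primes left open in \cite{CLS2}. It falls well short of a bound independent of $p$ for $E/\Q$ itself, which we do not prove. Our uniform bound holds only on average over the class group characters.

\subsection{Outline of the proofs}
As in \cite{CLS1}, we compare the $p$-adic and the complex sizes of a non-zero algebraic number attached to a motive congruent to $E$. Consider the $h$ unramified Hecke characters $\psi$ of $K$ satisfying $\psi(\alpha\OO_{K})=\alpha/\bar{\alpha}$. Since $p$ ramifies, $\alpha/\bar{\alpha}$ is congruent to $1$ modulo the prime above $p$ whenever $\alpha$ is prime to $p$. The reductions of the $\psi$'s are therefore exactly the characters of the class group.

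To each $\psi$ one attaches a period $P(\psi)$, which is a weighted sum of CM values of the modular form of $E$. By Waldspurger's formula its square is essentially the algebraic part of $L(E/K,\psi,1)$ (cf. \cite{BDP}), although we never use this. Let $v$ be the $p$-adic valuation, and let $S_{\psi}$ be the strict Selmer group of $E[p]$ twisted by the reduction of $\psi$. We prove the two inequalities
\begin{equation}\label{eq:two}
\dim S_{\psi}\leq8\,v\big(P(\psi)\big)+39;\qquad
\sum_{\psi}v\big(P(\psi)\big)\leq\Big(2+\frac{\mathscr{L}_{K}}{\log p}\Big)\cdot h .
\end{equation}

For the first, we twist the Heegner points of $p$-power conductor by $\psi$, following Soul\'e (cf. \cite[Chapter 6]{Rub}, and \cite{KO} for non-ordinary primes), and apply Kolyvagin's descent. The resulting class is linked to $P(\psi)$ by a reciprocity law. When $p$ splits in $K$ such a law is due to Castella and Hsieh \cite{CH}; for $p$-adic $L$-functions at non-split primes see \cite{AI}. We need a version at a ramified prime whose error term does not depend on $p$. In the spirit of Fontaine \cite{Fon} and Kato \cite{Kato}, we obtain it by pulling back the invariant differential of $E$ along Heegner points to the module of K\"ahler differentials of $\Zb$.

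The second inequality follows from the product formula, once it is known that no $P(\psi)$ vanishes. Here we use Rohrlich's observation \cite{Roh} that unramified twists of a Hecke character of infinite order tend to be Galois conjugate.

\medskip\noindent\emph{Organisation of the paper.}
Section 2 defines the periods and the twisted Kolyvagin classes. Section 3 proves the reciprocity law. Sections 4 and 5 establish the two inequalities in \eqref{eq:two}, and Section 6 deduces the results stated above.

\section{Heegner points, Hecke characters and periods}

\subsection{Conventions}
Fix $\Qb\subset\C$ and an embedding $\Qb\hookrightarrow\Qb_{p}$, and normalise $v$ by $v(p)=1$. From now on $K$ is admissible for $(E,p)$, and $p$ is large in terms of $E$ alone. In particular $p\geq7$, $\OO_{K}^{\ast}=\{\pm1\}$, and $h\leq|D|^{1/2}\log|D|<p$. Let $\fp$ be the prime of $K$ above $p$ and $\OO_{\fp}$ the completion of $\OO_{K}$ at $\fp$. For $c\geq1$ prime to $N$, set $\OO_{c}:=\Z+c\,\OO_{K}$ and let $K[c]$ be the ring class field of conductor $c$. The extension $K[p^{n}]/H$ is cyclic of degree $p^{n}$ and totally ramified above $p$.

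\begin{lemma}\label{image}
For every $c$ prime to $N$, the group $G_{K[c]}$ acts absolutely irreducibly on $E[p]$. Its image in $\mathrm{Aut}(T_{p}(E))$ contains a scalar not congruent to $1$ modulo $p$.
\end{lemma}

\begin{proof}
We use the description of the image of Galois for large $p$ given in \cite{Ser}. If $E$ has no complex multiplication, $G_{\Q}$ has image $\mathrm{GL}_{2}(\Z_{p})$. As $K[c]/\Q$ is solvable, the image of $G_{K[c]}$ contains the perfect group $\mathrm{SL}_{2}(\Z_{p})$.

If $E$ has complex multiplication by $K_{0}$, the image of $G_{K_{0}}$ is the Cartan subgroup $(\OO_{K_{0}}\otimes\Z_{p})^{\ast}$. The field $K_{0}$ is ramified at a prime dividing $N$, hence is not contained in $K[c]$. The abelianisation of the generalised dihedral group $\Gal(K[c]/\Q)$ has exponent two, so the image of $G_{K_{0}K[c]}$ contains all the squares of the Cartan subgroup. These include the scalar $4$ and an element with distinct eigenvalues modulo $p$. An element of $G_{K[c]}$ which is non-trivial on $K_{0}$ interchanges the two eigenlines.
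\end{proof}

\subsection{Heegner points}
For a lattice $\Lambda\subset\C$, let $\Delta(\Lambda)=g_{2}(\Lambda)^{3}-27g_{3}(\Lambda)^{2}$. Choose $\Omega_{K}\in\C^{\ast}$ with $\Delta(\Omega_{K}\OO_{K})=1$, and an ideal $\mathfrak{N}$ with $\OO_{K}/\mathfrak{N}\cong\Z/N\Z$.

A lattice $L\subset K$ has \emph{conductor} $c$ if its ring of multipliers is $\OO_{c}$. The pair $(A_{L},\omega_{L}):=(\C/\Omega_{K}L,dz)$ is defined over $\Qb$. If $c$ is prime to $N$, the $(\mathfrak{N}\cap\OO_{c})$-torsion subgroup $C_{L}$ of $A_{L}$ is cyclic of order $N$. Fix a modular parametrisation $\varphi:X_{0}(N)\to E$ with $\varphi(\infty)=0$, and set
\[
y(L):=\varphi(A_{L},C_{L})\in E(K[c]);\qquad y_{c}:=y(\OO_{c}).
\]
The Artin symbol of an ideal $\fa$ prime to $c$ sends $y(L)$ to $y(\fa^{-1}L)$, where $\fa$ is viewed as an invertible $\OO_{c}$-ideal.

Write $a_{q}$ for the trace of Frobenius of $E$ at $q$. For $j\geq1$, and for a prime $\ell\nmid cN$ inert in $K$, one has
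\begin{equation}\label{eq:norm}
\mathrm{Tr}_{K[cp^{j+1}]/K[cp^{j}]}\,y_{cp^{j+1}}=a_{p}y_{cp^{j}}-y_{cp^{j-1}};\qquad
\mathrm{Tr}_{K[c\ell]/K[c]}\,y_{c\ell}=a_{\ell}y_{c}.
\end{equation}
Moreover, modulo every prime above $\ell$, the point $y_{c\ell}$ is the image of $y_{c}$ under the $\ell$-power Frobenius. (See \cite[Proposition 3.7]{Gro91} and \cite[Section 4]{Nek}.)

\subsection{Hecke characters}\label{characters}
Let $\mathfrak{X}$ be the set of homomorphisms $\psi$ from the group of fractional ideals of $K$ to $\Qb^{\ast}$ such that $\psi(\alpha\OO_{K})=\alpha/\bar{\alpha}$ for all $\alpha\in K^{\ast}$. It is a principal homogeneous space under the character group of $\mathrm{Pic}(\OO_{K})$. Each $\psi(\fa)$ has absolute value one and generates the ideal $\fa\bar{\fa}^{-1}$.

Set $\mathscr{O}:=\OO_{\fp}[\mu_{h}]$. It is unramified over $\OO_{\fp}$, with uniformiser $\varpi=\sqrt{D}$; let $\F$ be its residue field. If $\alpha\in\OO_{p^{n}}$ is prime to $p$, then $\alpha/\bar{\alpha}\equiv1$ modulo $p^{n}\varpi$. Since $p\nmid h$, it follows that $\psi(\fa)\in\mathscr{O}^{\ast}$ for $\fa$ prime to $p$, and that there is a continuous character
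\[
\Psi:\Gal(K[p^{\infty}]/K)\longrightarrow\mathscr{O}^{\ast}
\]
taking the value $\psi(\fa)$ on the Artin symbol of $\fa$. It is congruent to $1$ modulo $p^{n}\varpi$ on $G_{K[p^{n}]}$, for every $n\geq0$. As $\psi$ runs through $\mathfrak{X}$, the reduction $\overline{\Psi}$ runs once through the characters $\Gal(H/K)\to\F^{\ast}$.

\subsection{Periods}
Let $\omega_{E}$ be a N\'eron differential of $E$. Let $f$ be the modular form of weight two, in the sense of \cite{Katz}, which corresponds to $\varphi^{\ast}\omega_{E}$ under the Kodaira--Spencer isomorphism. It is a non-zero rational multiple of the newform of $E$. It is $p$-integral, because $\varphi$ extends to the smooth models over $\Z_{p}$.

Write $\Nm(L)\in\Q^{\ast}$ for the generalised index of $L$ in $\OO_{K}$, and set
\[
\mathscr{F}(L):=\Nm(L)\cdot f(A_{L},C_{L},\omega_{L})\in\Qb .
\]
Then $\mathscr{F}(\alpha L)=(\bar{\alpha}/\alpha)\cdot\mathscr{F}(L)$ for $\alpha\in K^{\ast}$. For $\psi\in\mathfrak{X}$ and $n\geq0$ we may therefore define
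\[
P_{n}(\psi):=\sum_{[L]\in\mathrm{Pic}(\OO_{p^{n}})}\psi(L\OO_{K})\cdot\mathscr{F}(L);\qquad P(\psi):=P_{0}(\psi).
\]
Choosing representatives prime to $p$ shows that $v(P(\psi))\geq0$. For odd $n$, put $\delta_{n}:=0$ if $a_{p}\neq0$, and $\delta_{n}:=(n-1)/2$ if $a_{p}=0$.

\begin{lemma}\label{periods}
For every odd $n\geq3$ one has $0\leq v(P_{n}(\psi))\leq v(P(\psi))+\delta_{n}+1$.
\end{lemma}

\begin{proof}
The relation $T_{p}f=a_{p}f$ says that the sum of $\mathscr{F}(L')$ over the sublattices $L'\subset L$ of index $p$ equals $a_{p}\mathscr{F}(L)$. Let $L$ have conductor $p^{j}$. Then $p$ of these sublattices satisfy $L'\OO_{p^{j}}=L$ and represent the fibre of $\mathrm{Pic}(\OO_{p^{j+1}})$ above $[L]$. The remaining one is $pL\OO_{p^{j-1}}$ if $j\geq1$, and $\fp L$ if $j=0$. As $\psi(\fp)=\pm1$, we find $P_{n}(\psi)=e_{n}P(\psi)$ for the integers $e_{n}$ given by
\[
e_{0}=1;\qquad e_{1}=a_{p}-\psi(\fp);\qquad e_{j+1}=a_{p}e_{j}-pe_{j-1}.
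\]
By Hasse's bound, each of $a_{p}$ and $e_{1}$ is either zero or prime to $p$. If $a_{p}=0$, then $e_{n}=\pm p^{\delta_{n}}$. If $a_{p}e_{1}\neq0$, then $e_{n}$ is prime to $p$. If $e_{1}=0$, then $a_{p}=\pm1$ and $e_{n}\equiv-pa_{p}^{n-2}$ modulo $p^{2}$.
\end{proof}

\subsection{Twisted Kolyvagin classes}\label{classes}
Fix $\psi\in\mathfrak{X}$ and an odd integer $n\geq3$. Set
\[
T:=T_{p}(E)\otimes_{\Z_{p}}\mathscr{O}(\Psi^{-1});\qquad M:=H(E[p^{n}]),
\]
and let $\tau$ be complex conjugation. A \emph{Kolyvagin prime} is a prime $\ell\nmid ND$ whose Frobenius in $\Gal(M/\Q)$ is conjugate to $\tau$. Then $p^{n}$ divides $\ell+1$ and $a_{\ell}$, and the prime $\lambda=\ell\OO_{K}$ splits completely in $M\cdot K[p^{n}]$. Hence $G_{K_{\lambda}}$ acts trivially on $T/p^{n}T$.

Let $m$ be a square-free product of Kolyvagin primes and let $0\leq j\leq n$. The group $\Gal(K[mp^{j}]/K[p^{j}])$ is the product over $\ell\mid m$ of the cyclic groups $\Gal(K[\ell]/H)$ of order $\ell+1$. Fix generators $\sigma_{\ell}$ of these groups, and put $\mathbf{D}_{m}:=\prod_{\ell\mid m}\sum_{i=1}^{\ell}i\sigma_{\ell}^{i}$. Lemma \ref{image} gives $E(K[mp^{j}])[p]=0$. As in \cite{Kol} and \cite[Section 4]{Gro91}, the Kummer image of $\mathbf{D}_{m}y_{mp^{j}}$ then descends to a unique class $c_{j}(m)\in H^{1}(K[p^{j}],E[p^{n}])$. Define
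\[
\kappa_{j}(m):=\mathrm{cor}_{K[p^{j}]/K}\big(c_{j}(m)\otimes1\big)\in H^{1}(K,T/p^{j}T);\qquad\kappa(m):=\kappa_{n}(m).
\]

When evaluating classes at $\lambda$, we always use a place of $\Qb$ above $\ell$ whose Frobenius $\Fr_{\ell}$ restricts to $\tau$ on $M$. We write $\Fr_{\lambda}:=\Fr_{\ell}^{2}$, and lift $\sigma_{\ell}$ to the inertia group of that place.

\begin{proposition}\label{kolyvagin}
$1.$ The class $\kappa(m)$ is unramified outside $Npm$.

$2.$ If $\ell\nmid m$ is a Kolyvagin prime, then $\kappa(m\ell)(\sigma_{\ell})=\tau\cdot\kappa(m)(\Fr_{\lambda})$, where $\tau$ acts on the first factor of $E[p^{n}]\otimes\mathscr{O}$.

$3.$ The image of $\kappa(m)$ in $H^{1}(K,T/p^{\delta_{n}}T)$ is zero.
\end{proposition}

\begin{proof}
$1.$ Kummer classes are unramified outside $Np$, and $K[mp^{n}]/K$ is unramified outside $mp$.

$2.$ Let $Q\in E(\overline{\F}_{\ell})$ be such that $p^{n}Q$ is the reduction of $\mathbf{D}_{m}y_{mp^{n}}$, and let $\phi$ be the $\ell$-power Frobenius. Then $c_{n}(m)(\Fr_{\lambda})$ reduces to $(\phi^{2}-1)Q$. Put $R:=\mathbf{D}_{m\ell}y_{m\ell p^{n}}$, and choose $R'$ with $p^{n}R'=R$. The class $c_{n}(m\ell)$ is represented by $g\mapsto(g-1)R'-p^{-n}(g-1)R$, the last division being performed in $E(K[m\ell p^{n}])$. By \eqref{eq:norm},
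\[
(\sigma_{\ell}-1)R=(\ell+1)\mathbf{D}_{m}y_{m\ell p^{n}}-a_{\ell}\mathbf{D}_{m}y_{mp^{n}}.
\]
The congruence following \eqref{eq:norm} shows that $c_{n}(m\ell)(\sigma_{\ell})$ reduces to $(a_{\ell}-(\ell+1)\phi)Q$. Since $\phi^{2}-a_{\ell}\phi+\ell=0$, this equals $-\ell\phi^{-1}(\phi^{2}-1)Q$, and $-\ell\phi^{-1}$ acts as $\tau$ on $E[p^{n}]$. The same computation applies to all the conjugates of the Heegner points over $K$. The claim follows on summing with the weights $\Psi^{-1}$.

$3.$ We may assume $a_{p}=0$. For $1\leq j<n$, equation \eqref{eq:norm} gives $\mathrm{cor}\,c_{j+1}(m)=-\mathrm{res}\,c_{j-1}(m)$ over $K[p^{j}]$. Hence $\kappa_{j+1}(m)=-p\cdot\kappa_{j-1}(m)$ in $H^{1}(K,T/p^{j-1}T)$. Multiplication by $p$ on $T/p^{i+1}T$ factors through $T/p^{i}T$. Induction on $i$ then shows that $\kappa_{2i+1}(m)$ vanishes in $H^{1}(K,T/p^{i}T)$.
\end{proof}

\section{A reciprocity law at the ramified prime}

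Let $\Phi\subset\Qb_{p}$ be the maximal unramified extension of $K_{\fp}$, and let $I:=\Gal(\Qb_{p}/\Phi)$ be the inertia group. This section is devoted to the following result.

\begin{theo}\label{reciprocity}
Let $1\leq k\leq n$. If the image of $\kappa(1)$ in $H^{1}(I,T/p^{k}T)$ is zero, then $v(P_{n}(\psi))\geq k-3$.
\end{theo}

The proof is given in Section \ref{proofrec}, after we have computed the pull-back of $\omega_{E}$ along a Heegner point.

\subsection{The local tower}
Set $\Phi_{r}:=\Phi\cdot K[p^{r}]$ and $I_{r}:=\Gal(\Qb_{p}/\Phi_{r})$ for $r\leq\infty$. Let $\gamma$ be a topological generator of $\Gamma:=\Gal(\Phi_{\infty}/\Phi)\cong\OO_{\fp}^{\ast}/\Z_{p}^{\ast}\cong\Z_{p}$, and put
\[
\varepsilon_{r}:=\sum_{i=1}^{r}\frac{1}{2p^{i}}<\frac{1}{4}.
\]
A character of $\Gamma$ of order $p^{j}$ has conductor $\fp^{2j}$. By the conductor-discriminant formula, the different of $\Phi_{r}/\Phi$ has valuation $r-2\varepsilon_{r}$. Let $\mathrm{tr}:\Phi_{\infty}\to\Phi$ be Tate's normalised trace \cite{Tate}, equal to $p^{-r}\mathrm{Tr}_{\Phi_{r}/\Phi}$ on $\Phi_{r}$. For $x\in\Phi_{\infty}$ and $s\in\Z$ we deduce that
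\begin{equation}\label{eq:trace}
v(x)\geq s\ \Longrightarrow\ v(\mathrm{tr}\,x)\geq s-1/2 .
\end{equation}

We also use the theorem of Ax \cite{Ax}. Let $\Phi'$ be an algebraic extension of $\Q_{p}$, and let $x\in\Qb_{p}$ satisfy $v(gx-x)\geq s$ for all $g\in G_{\Phi'}$. Then some $x_{0}\in\Phi'$ satisfies $v(x-x_{0})\geq s-p/(p-1)^{2}\geq s-1/2$.

The functions $j^{1/3}$ and $(j-1728)^{1/2}$ are modular of level dividing $6$, so their values at $\OO_{K}$ are unramified at $\fp$. It follows that $(A_{0},\omega_{0}):=(A_{\OO_{K}},\omega_{\OO_{K}})$ is defined over $\Phi$. It has good reduction, and $\omega_{0}$ is a N\'eron differential. The group $I$ fixes the prime-to-$p$ torsion of $A_{0}$, and acts on $T_{p}(A_{0})$ by a character $\rho:I\to\OO_{\fp}^{\ast}$.

For $u\in\OO_{\fp}^{\ast}$, let $u\star L$ be the lattice obtained from $L$ by multiplying its component at $p$ by $u$. After scaling $L$ by a rational number, $A_{L}$ is the quotient of $A_{0}$ by $L/\OO_{K}$. Consequently, for $\sigma\in I$,
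\begin{equation}\label{eq:inertia}
(A_{L},C_{L},\omega_{L})^{\sigma}\cong\big(A_{\rho(\sigma)\star L},C_{\rho(\sigma)\star L},\omega_{\rho(\sigma)\star L}\big).
\end{equation}
If $\alpha\in\OO_{K}$ is congruent to $\rho(\sigma)$ modulo $p^{r}$, this shows that $\sigma$ acts on $K[p^{r}]$ as the Artin symbol of $\alpha\OO_{K}$. Thus $\Psi=\rho/\bar{\rho}$ on $I$, and $\rho$ maps $I$ onto $\OO_{\fp}^{\ast}/\Z_{p}^{\ast}$. In particular
\begin{equation}\label{eq:gamma}
v\big(\Psi(\gamma)^{p^{r}}-1\big)=r+1/2 .
\end{equation}

\subsection{K\"ahler differentials}
Let $\Om:=\Omega^{1}_{\Zb/\Z_{p}}$. We need two facts from \cite[Sections 1 and 2]{Fon}. First, $\Om$ is isomorphic to $\Qb_{p}/\Zb$ as a $\Zb$-module. Second, if $\pi$ is a uniformiser of $\Phi_{r}$, the annihilator of $d\pi\in\Om$ is generated by the absolute different of $\Phi_{r}$, whose valuation is $r+1/2-2\varepsilon_{r}$.

A point $y\in E(\Qb_{p})=E(\Zb)$ defines an element $y^{\ast}\omega_{E}\in\Om$. The map $y\mapsto y^{\ast}\omega_{E}$ is Galois equivariant, and it is additive because $\omega_{E}$ is invariant.

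Let $A$ be an elliptic curve over $\Zb$ with N\'eron differential $\omega$. On the moduli stack of elliptic curves over $\Z_{p}$, the Kodaira--Spencer map identifies the square of the Hodge bundle with the sheaf of differentials. Pulling it back along $A$ and evaluating at $\omega^{2}$ gives an element $\ks(A,\omega)\in\Om$. Its formation commutes with the Galois action. For a unit $u$, an isogeny $\beta:A\to A'$ of degree prime to $p$, and a cyclic subgroup $C\subset A$ of order $N$, one has
\begin{equation}\label{eq:ks}
\begin{gathered}
\ks(A,u\omega)=u^{2}\,\ks(A,\omega);\qquad\ks(A,\beta^{\ast}\omega')=\deg(\beta)\cdot\ks(A',\omega');\\
\varphi(A,C)^{\ast}\omega_{E}=f(A,C,\omega)\cdot\ks(A,\omega).
\end{gathered}
\end{equation}
The first and the last formula hold by definition. For the second, one may assume that $\beta$ has prime degree $q$. It is then an identity of differentials on the smooth stack $\mathscr{Y}_{0}(q)$ over $\Z_{p}$, and can be checked over $\C$. There it says that passing from $\Z+z\Z$ to $\Z+(z/q)\Z$ divides the differential of the modulus $z$ by $q$.

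\subsection{Quasi-canonical liftings}
Write $A_{r}$ for the curve attached to the lattice $\OO_{p^{r}}$. It is a quasi-canonical lifting in the sense of Gross \cite{Gro86}, and is defined over $\Phi_{r}$. Part 1 of the next lemma is the computation of \cite{NT}, and Part 2 rephrases \cite[Proposition 5.3]{Gro86}. We include the proofs, which are short.

\begin{lemma}\label{quasi}
Let $r\geq1$, and let $\mu\in\Zb$ have valuation $\varepsilon_{r}$.

$1.$ The differential $\omega:=p^{-r}\mu\cdot\omega_{\OO_{p^{r}}}$ is a N\'eron differential of $A_{r}$.

$2.$ The annihilator of $\ks(A_{r},\omega)$ is generated by an element of valuation $r+1/2-2\varepsilon_{r}$.
\end{lemma}

\begin{proof}
All the curves involved are supersingular. For an isogeny of one-dimensional formal groups, the valuation of the derivative is the sum of the valuations of the non-zero points of the kernel.

$1.$ The formal group of $A_{0}$ is a Lubin--Tate group for $\OO_{\fp}$. A point with annihilator $\fp^{j}$ therefore has valuation $1/(2(p-1)p^{j-1})$. The kernel of the isogeny $A_{0}\to A_{r}$, $z\mapsto p^{r}z$, is cyclic. For $1\leq i\leq r$ it has $(p-1)p^{i-1}$ points of order $p^{i}$, each with annihilator $\fp^{2i}$. The derivative thus has valuation $\varepsilon_{r}$. Since $\omega$ pulls back to $\mu\omega_{0}$, the claim follows.

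$2.$ By the same computation, the derivative of $A_{r-1}\to A_{r}$ has valuation $t:=1/(2p^{r})$. The $p-1$ non-zero points in the kernel of the dual isogeny then have valuation $(1-t)/(p-1)$, while the valuations of the other non-zero points of $A_{r}[p]$ add up to $t$. So $(p,t)$ is a vertex of the Newton polygon of multiplication by $p$. This means that the lift $E_{p-1}$ of the Hasse invariant has valuation $t$ at $A_{r}$, which is the valuation of a uniformiser of $\Phi_{r}$.

The affine curve $Y$ over $\Z_{p}$ which classifies pairs $(A,\omega)$ of discriminant $1$ is \'etale over the moduli stack, and $E_{p-1}$ is a function on $Y$. After scaling $\omega$ by a unit, $(A_{r},\omega)$ is a point of $Y$ over the integers of $\Phi_{r}$, at which $E_{p-1}$ takes as value a uniformiser $\pi$. Hence each of $\ks(A_{r},\omega)$ and $d\pi$ is a multiple of the other.
\end{proof}

Let $L$ have conductor $p^{r}$, with $L\OO_{K}$ prime to $p$. Then $p^{-r}\mu\,\omega_{L}$ is again a N\'eron differential, and by \eqref{eq:ks} the element
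\[
\vartheta(L):=p\mu^{-2}\cdot\ks(A_{L},p^{-r}\mu\,\omega_{L})\in\Om
\]
does not depend on $\mu$. Put $\vartheta_{r}:=\vartheta(\OO_{p^{r}})$.

\begin{proposition}\label{theta}
$1.$ The annihilator of $\vartheta_{r}$ is $p^{r-1}\varpi\Zb$.

$2.$ For every $\sigma\in I$ one has $\sigma\vartheta_{r}=\Psi(\sigma)\cdot\vartheta_{r}$.

$3.$ If $L$ has conductor $p^{r}$ and $L\otimes\Z_{p}=\OO_{p^{r}}\otimes\Z_{p}$, then $p^{r}\mathscr{F}(L)$ is an integer of $\Phi_{r}$ and
\[
p\cdot y(L)^{\ast}\omega_{E}=p^{r}\mathscr{F}(L)\cdot\vartheta_{r}.
\]
\end{proposition}

\begin{proof}
Part 1 restates Lemma \ref{quasi}(2). By \eqref{eq:ks}, $\vartheta(\alpha L)=\alpha^{2}\vartheta(L)$ for $\alpha\in K^{\ast}$ prime to $p$, and $\vartheta(L)=p^{-r}\Nm(L)\cdot\vartheta_{r}$ for $L$ as in Part 3. For such an $L$, the last formula of \eqref{eq:ks} gives
\[
p\cdot y(L)^{\ast}\omega_{E}=p^{2r}f(A_{L},C_{L},\omega_{L})\cdot\vartheta(L).
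\]
The coefficient lies in $\mu^{2}\Zb$, and it lies in $\Phi_{r}$ by \eqref{eq:inertia}. This proves Part 3.

Let $\sigma\in I$, and let $\alpha\in\OO_{K}$ be close to $\rho(\sigma)$. Then $\rho(\sigma)\star\OO_{p^{r}}=\alpha L$, where $L$ is as in Part 3 and $\Nm(L)=p^{r}/\alpha\bar{\alpha}$. By \eqref{eq:inertia}, $\sigma\vartheta_{r}=\vartheta(\alpha L)=(\alpha/\bar{\alpha})\cdot\vartheta_{r}$. Letting $\alpha$ tend to $\rho(\sigma)$ yields Part 2.
\end{proof}

\subsection{Proof of Theorem \ref{reciprocity}}\label{proofrec}
Choose ideals $\fa_{1},\dots,\fa_{h}$ prime to $p$ which represent $\mathrm{Pic}(\OO_{K})$. Put $L_{i}:=\fa_{i}^{-1}\OO_{p^{n}}$, and define
\[
y:=\sum_{i}y(L_{i})\otimes\psi(\fa_{i})^{-1}\in E(\Phi_{n})\otimes\mathscr{O};\qquad
a:=p^{n}\sum_{i}\psi(\fa_{i})^{-1}\mathscr{F}(L_{i})\in\Phi_{n}.
\]
By the double coset formula, the restriction of $\kappa(1)$ to $I$ is the corestriction from $I_{n}$ of the Kummer class of $y$. As $\sigma$ runs through $I/I_{n}$, the lattices $\rho(\sigma)\star L_{i}$ represent $\mathrm{Pic}(\OO_{p^{n}})$, and they generate the same $\OO_{K}$-ideals as the $L_{i}$. Hence \eqref{eq:inertia} gives
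\begin{equation}\label{eq:tra}
\mathrm{tr}(a)=P_{n}(\psi).
\end{equation}

Take $r>n+k$ and set $\mathfrak{c}:=p^{r-1}\varpi\Zb$. The submodule $\Zb\vartheta_{r}$ is the $\mathfrak{c}$-torsion of $\Om$, so it contains $\Om[p^{k}]$ and $\vartheta_{n}$. Write $\vartheta_{n}=b\vartheta_{r}$, with $v(b)=r-n$. By Proposition \ref{theta}(2), $b$ is fixed by $I$ modulo $\mathfrak{c}$. Ax's theorem provides $b_{0}\in\Phi$ with $v(b-b_{0})\geq r-1$. Then $v(b_{0})=r-n$ and $p\vartheta_{n}=pb_{0}\vartheta_{r}$.

Consider the $I$-equivariant homomorphism
\[
w:E(\Qb_{p})\otimes\mathscr{O}\longrightarrow\Om;\qquad z\otimes t\longmapsto p^{2}t\cdot z^{\ast}\omega_{E}.
\]
Proposition \ref{theta}(3) gives $w(y)=p^{k}x\cdot\vartheta_{r}$, where $x:=p^{1-k}ab_{0}$ is an integer of $\Phi_{n}$. The image under $w$ of the Kummer class of $y$ is therefore represented by the cocycle
\[
I_{n}\longrightarrow\Om[p^{k}];\qquad g\longmapsto(g-1)(x\vartheta_{r})=(\Psi(g)-1)\,x\cdot\vartheta_{r}.
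\]

The basis $\vartheta_{r}$ identifies $\Om[p^{k}](\Psi^{-1})$ with an $I$-submodule $X$ of $\Zb/\mathfrak{c}$, and $w$ induces a morphism of $I$-modules $T/p^{k}T\to X$. The twist does not change the action of $I_{n}$, because $k\leq n$. Our cocycle becomes $g\mapsto(\Psi(g)-1)x$. It is inflated from $\Gamma^{p^{n}}$ and takes values in $X':=X^{I_{\infty}}$. Evaluation at the generators identifies the corestriction $H^{1}(\Gamma^{p^{n}},X')\to H^{1}(\Gamma,X')$ with the projection
\[
X'/(\gamma^{p^{n}}-1)X'\longrightarrow X'/(\gamma-1)X' .
\]
Inflation is injective and commutes with corestriction. The hypothesis of the theorem thus yields $u\in\Zb$, fixed by $I_{\infty}$ modulo $\mathfrak{c}$, such that
\[
\big(\Psi(\gamma)^{p^{n}}-1\big)x\equiv\gamma u-u\pmod{\mathfrak{c}}.
\]
By Ax's theorem we may replace $u$ with an element of $\Phi_{\infty}$, at the cost of weakening the modulus to $p^{r-1}$. Now apply $\mathrm{tr}$, which kills $\gamma u-u$. Using \eqref{eq:trace}, \eqref{eq:gamma} and \eqref{eq:tra}, we obtain
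\[
(n+1/2)+(1-k)+v\big(P_{n}(\psi)\big)+(r-n)\geq r-3/2 .
\]
This is the required inequality. \qed

\section{A descent \`a la Kolyvagin}

For $\psi\in\mathfrak{X}$, set $W:=T/\varpi T$ and $W^{\ast}:=E[p]\otimes\F(\overline{\Psi})$. The Weil pairing induces a perfect pairing $e:W\times W^{\ast}\to\F(1)$. Let $S_{\psi}\subset H^{1}(K,W^{\ast})$ be the space of classes which are unramified outside $Np$ and locally trivial at the primes dividing $Np$.

\begin{theo}\label{descent}
If $P(\psi)\neq0$, then $\dim_{\F}S_{\psi}\leq8\,v(P(\psi))+39$.
\end{theo}

\subsection{The choice of Kolyvagin primes}
Let $V:=E[p]\otimes\F$ and $\mathscr{H}:=H^{1}(H,V)$. Since $p\nmid h$, restriction embeds $H^{1}(K,W)$ and $H^{1}(K,W^{\ast})$ in $\mathscr{H}$. The involution $\tau$ gives decompositions $V=V^{+}\oplus V^{-}$ into lines and $\mathscr{H}=\mathscr{H}_{+}\oplus\mathscr{H}_{-}$; we denote components by the same signs. Say that $x,s\in\mathscr{H}$ are \emph{linked} if
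\[
x_{+}\otimes s_{-}+s_{+}\otimes x_{-}\neq0\quad\text{in }\mathscr{H}_{+}\otimes_{\F}\mathscr{H}_{-}.
\]

\begin{lemma}\label{cebotarev}
$1.$ If $x\neq0$, there are infinitely many Kolyvagin primes with $x(\Fr_{\lambda})\neq0$.

$2.$ If $x$ and $s$ are linked, there are infinitely many Kolyvagin primes with
$e\big(\tau\cdot x(\Fr_{\lambda}),s(\Fr_{\lambda})\big)\neq0$.
\end{lemma}

\begin{proof}
The scalar provided by Lemma \ref{image} shows that $H^{1}(\Gal(M/H),V)=0$, so $\mathscr{H}$ embeds in $\mathrm{Hom}(G_{M},V)$. Let $u_{1},\dots,u_{t}\in\mathscr{H}$ be linearly independent. The image $U$ of $(u_{1},\dots,u_{t}):G_{M}\to V^{t}$ is an additive subgroup stable under $G_{H}$. It spans $V^{t}$ over $\F$: otherwise, by absolute irreducibility, there would be a linear relation among the $u_{i}$.

Given $g\in G_{M}$, \v{C}ebotarev's theorem provides infinitely many Kolyvagin primes with $\Fr_{\ell}=\tau g$ on any prescribed finite Galois extension of $\Q$ containing $M$. For such a prime,
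\begin{equation}\label{eq:frob}
x(\Fr_{\lambda})=x(\tau g\tau)+x(g)=2\,x_{+}(g)^{+}+2\,x_{-}(g)^{-},
\end{equation}
and similarly for $s$. Part 1 follows. The expression in Part 2 equals
\[
4\,e\big(x_{+}(g)^{+},s_{-}(g)^{-}\big)+4\,e\big(s_{+}(g)^{+},x_{-}(g)^{-}\big).
\]
Take for the $u_{i}$ the union of a basis of $\F x_{+}+\F s_{+}$ and a basis of $\F x_{-}+\F s_{-}$. The expression is then the value at $(u_{i}(g))_{i}$ of a quadratic form on $V^{t}$, which is non-zero because $x$ and $s$ are linked. If this form vanished on the group $U$, its polar form would vanish on the span of $U$. This is impossible, as $p$ is odd.
\end{proof}

\subsection{Lowering the divisibility}
Let $\ind(m)$ be the largest $i\leq2n$ such that $\kappa(m)$ vanishes in $H^{1}(K,T/\varpi^{i}T)$. Suppose that $i\leq\ind(m)$ and $i<2n$, and consider the exact sequence
\[
0\longrightarrow W\stackrel{\varpi^{i}}{\longrightarrow}T/\varpi^{i+1}T\longrightarrow T/\varpi^{i}T\longrightarrow0 .
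\]
As $H^{0}(K,W)=0$, the reduction of $\kappa(m)$ modulo $\varpi^{i+1}$ comes from a unique class $x_{i}(m)\in H^{1}(K,W)$. This class is unramified outside $Npm$, and it is non-zero precisely if $i=\ind(m)$.

Let $S(m)\subset S_{\psi}$ be the subspace of classes which are locally trivial at the primes dividing $m$. Each prime factor of $m$ imposes at most two linear conditions.

\begin{lemma}\label{step}
Assume that $\ind(m)<2n$ and $\dim S(m)\geq4$. Then $\ind(m')<\ind(m)$ for some multiple $m'$ of $m$ having at most two more prime factors.
\end{lemma}

\begin{proof}
Write $i:=\ind(m)$ and $x:=x_{i}(m)$. We first show:
\begin{itemize}
\item[$(\ast)$] if $x$ is linked to some $s\in S(m)$, then $\ind(m\ell)<i$ for some $\ell$.
\end{itemize}
Choose $\ell\nmid m$ as in Lemma \ref{cebotarev}(2), and suppose that $\ind(m\ell)\geq i$. By Proposition \ref{kolyvagin}(2), the class $x_{i}(m\ell)$ takes the value $\tau\cdot x(\Fr_{\lambda})$ on $\sigma_{\ell}$. Its local Tate pairing at $\lambda$ with the unramified class $s$ is then non-zero. All the other local pairings vanish: $s$ is trivial at the primes dividing $Npm$, and both classes are unramified elsewhere. This contradicts the global reciprocity law and proves $(\ast)$.

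Next choose $\ell\nmid m$ with $x(\Fr_{\lambda})\neq0$. Proposition \ref{kolyvagin}(2) gives $\ind(m\ell)\leq i$, and we may assume that equality holds. Put $x':=x_{i}(m\ell)$. By $(\ast)$, applied to $m$ or to $m\ell$, it suffices to find $s\in S(m\ell)$ linked to $x$ or to $x'$. Note that $\dim S(m\ell)\geq2$.

If both components of $x$ are non-zero, the classes not linked to $x$ form the line $\F\cdot(x_{+}-x_{-})$, and we are done. The same applies to $x'$. There remains the case where $x\in\mathscr{H}_{\epsilon}$ and $x'\in\mathscr{H}_{\epsilon'}$ for two signs $\epsilon,\epsilon'$. By \eqref{eq:frob}, $x'(\sigma_{\ell})=\tau\cdot x(\Fr_{\lambda})$ is a non-zero element of $V^{\epsilon}$. On the other hand, $\Fr_{\ell}$ acts on tame inertia by $\ell\equiv-1\pmod p$, which forces $x'(\sigma_{\ell})\in V^{-\epsilon'}$. Thus $\epsilon'=-\epsilon$, and every non-zero $s$ is linked to $x$ or to $x'$.
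\end{proof}

\subsection{Proof of Theorem \ref{descent}}
Choose the odd integer $n$ so large that $n\geq v(P(\psi))+\delta_{n}+5$. By Lemma \ref{periods}, the integer $k:=\lfloor v(P_{n}(\psi))\rfloor+4$ lies between $1$ and $n$. Theorem \ref{reciprocity} shows that $\kappa(1)$ is non-zero modulo $p^{k}$. Hence $\ind(1)\leq2k-1<2n$, and
\[
j:=\ind(1)-2\delta_{n}\leq2\,v\big(P(\psi)\big)+9 .
\]
By Proposition \ref{kolyvagin}(3), $\ind(m)\geq2\delta_{n}$ for every $m$; in particular $j\geq0$. If $S_{\psi}$ had dimension at least $4(j+1)$, we could apply Lemma \ref{step} $j+1$ times, starting from $m=1$, and reach an $m$ with $\ind(m)<2\delta_{n}$. Therefore $\dim S_{\psi}\leq4j+3\leq8\,v(P(\psi))+39$. \qed

\section{Non-vanishing and size of the periods}

The goal of this section is the following theorem.

\begin{theo}\label{size}
The period $P(\psi)$ is non-zero for every $\psi\in\mathfrak{X}$, and
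\[
\sum_{\psi\in\mathfrak{X}}v\big(P(\psi)\big)\leq\Big(2+\frac{\mathscr{L}_{K}}{\log p}\Big)\cdot h .
\]
\end{theo}

\subsection{Conjugates of the periods}
For a fractional ideal $\fb$ set $\nu(\fb):=\mathrm{vol}(\C/\fb)\cdot|\Delta(\fb)|^{1/6}$. It depends only on the class of $\fb$. Kronecker's limit formula \cite[Chapter 20]{Lang}, summed over the ideal classes, reads
\begin{equation}\label{eq:kronecker}
-\frac{1}{h}\sum_{[\fb]}\log\nu(\fb)=\frac{1}{2}\log|D|+\mathscr{L}_{K}+c_{1},
\end{equation}
with $c_{1}$ an absolute constant. We also recall that $\Delta(\OO_{K})/\Delta(\fb)$ is an algebraic number generating the ideal $\fb^{12}$ \cite[Chapter 12]{Lang}.

\begin{lemma}\label{conjugates}
There are positive integers $B$ and $B'$, depending only on $f$, with the following properties.

$1.$ $B\cdot P(\psi)$ is an algebraic integer.

$2.$ For $\sigma\in G_{K}$, the number $P(\psi)^{\sigma}$ is the product of $P(\psi^{\sigma})$ and an algebraic unit.

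$3.$ If $\sigma\in G_{K}$ and $A_{0}^{\sigma}\cong\C/\fb$, then $|P(\psi)^{\sigma}|\leq B'h/\nu(\fb)$.
\end{lemma}

\begin{proof}
$1.$ The function $f^{6}/\Delta$ is regular on $Y_{0}(N)$, so $B^{6}f^{6}/\Delta$ is integral over $\Z[j]$ for a suitable $B$. The number $\psi(\fa)\Nm(\fa)$ generates $\fa^{2}$, and $\Delta(\Omega_{K}\fa)$ generates $\fa^{-12}$. Up to a unit, $(\psi(\fa)\mathscr{F}(\fa))^{6}$ is thus the value of $f^{6}/\Delta$ at a point with integral $j$-invariant.

$2.$ Write $(A_{0},\omega_{0})^{\sigma}=(\C/\Omega'\fb,dz)$, so that $\Delta(\Omega'\fb)=1$. Since $\sigma$ respects the action of $\OO_{K}$, it carries $(A_{\fa},\omega_{\fa})$ to $(\C/\Omega'\fa\fb,dz)$ for every ideal $\fa$, compatibly with the $\mathfrak{N}$-torsion. Hence $\mathscr{F}(\fa)^{\sigma}=t\cdot\mathscr{F}(\fa\fb)$, where $t:=(\Omega_{K}/\Omega')^{2}\,\Nm(\fb)^{-1}$. It follows that
\[
P(\psi)^{\sigma}=t\,\psi^{\sigma}(\fb)^{-1}\cdot P(\psi^{\sigma}).
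\]
As $(\Omega_{K}/\Omega')^{12}=\Delta(\OO_{K})/\Delta(\fb)$, both $t$ and $\psi^{\sigma}(\fb)$ generate $\fb\bar{\fb}^{-1}$.

$3.$ Since $f$ is a cusp form, $\mathrm{vol}(\C/\Lambda)\cdot|f(\C/\Lambda,C,dz)|$ is bounded by some $B'$. This gives $|\mathscr{F}(\fa)^{\sigma}|\leq B'/\mathrm{vol}(\C/\Omega'\fb)=B'/\nu(\fb)$.
\end{proof}

For a positive divisor $t$ of $d$, let $\mathfrak{d}_{t}$ be the ideal whose square is $t\OO_{K}$. By genus theory these ideals represent, without repetition, the $2$-torsion subgroup $\mathscr{C}$ of $\mathrm{Pic}(\OO_{K})$. Note that $\psi(\mathfrak{d}_{t})=\pm1$. The next lemma is a variant of the main result of \cite{Roh}.

\begin{lemma}\label{orbit}
The conjugates of $\psi$ over $K$ are the characters $\psi\eta$, where $\eta$ runs through all the characters of $\mathrm{Pic}(\OO_{K})/\mathscr{C}$.
\end{lemma}

\begin{proof}
Let $\mathscr{M}\subset\Qb^{\ast}$ be the group generated by $K^{\ast}$ and the values of $\psi$. If $\psi(\fa)$ is the product of an element of $K^{\ast}$ and a root of unity, then $\fa\bar{\fa}^{-1}$ is principal, so $[\fa]\in\mathscr{C}$. Conversely $\psi(\fa)\in K^{\ast}$ when $[\fa]\in\mathscr{C}$. Therefore $\mathscr{M}/K^{\ast}\cong\mathrm{Pic}(\OO_{K})/\mathscr{C}$, and the only roots of unity in $\mathscr{M}$ are $\pm1$. In particular $1+\sqrt{-1}\notin\mathscr{M}$.

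A theorem of Kneser \cite{Kne} asserts that $[K(\mathscr{M}):K]=[\mathscr{M}:K^{\ast}]$ under two conditions: every root of unity of odd prime order in $\mathscr{M}$ lies in $K$, and $\sqrt{-1}\in K$ if $1+\sqrt{-1}\in\mathscr{M}$. Both hold here, so $\psi$ has $h/\#\mathscr{C}$ conjugates. Each of them agrees with $\psi$ on the ideals whose class lies in $\mathscr{C}$, and the lemma follows by counting.
\end{proof}

\subsection{Proof of Theorem \ref{size}}
Suppose that $P(\psi)=0$. By Lemmas \ref{conjugates}(2) and \ref{orbit}, $P(\psi\eta)=0$ for every character $\eta$ of $\mathrm{Pic}(\OO_{K})/\mathscr{C}$. Fourier inversion gives
\[
\sum_{t\mid d}\psi(\mathfrak{d}_{t})\cdot\mathscr{F}(\mathfrak{d}_{t}\fa)=0
\]
for every ideal $\fa$. This says that the weight-two form $\sum_{t\mid d}\psi(\mathfrak{d}_{t})\,t\,f(tz)$ on $\Gamma_{0}(Nd)$ vanishes at the point of $Y_{0}(Nd)$ given by $A_{\fa}$ and its $\mathfrak{N}\mathfrak{d}_{d}$-torsion. We obtain $h$ zeros with distinct $j$-invariants. The form is non-zero, since its first Fourier coefficient is that of $f$. By the valence formula it has at most $[\mathrm{SL}_{2}(\Z):\Gamma_{0}(Nd)]$ zeros. As $d\leq|D|^{1/3}$, this index is $O_{N}(|D|^{2/5})$. For large $p$ this contradicts Siegel's bound $h\gg|D|^{9/20}$.

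Thus $\Pi:=\prod_{\psi}B\cdot P(\psi)$ is a non-zero algebraic integer. By Lemma \ref{conjugates}(2), the ideal it generates is stable under $G_{K}$. Since $\fp$ is the only prime of $K$ above $p$, the number $\Pi$ has the same valuation at all the places above $p$. Taking the norm to $\Q$ shows that $v(\Pi)\log p$ is at most the mean of $\log|\Pi^{\sigma}|$ over $\sigma\in G_{K}$. The class of $\fb$ in Lemma \ref{conjugates}(3) is uniformly distributed as $\sigma$ varies. Equation \eqref{eq:kronecker} then gives
\[
\log p\cdot\sum_{\psi}v\big(P(\psi)\big)\leq h\Big(\log(BB'h)+\frac{1}{2}\log|D|+\mathscr{L}_{K}+c_{1}\Big).
\]
Since $h\leq|D|^{1/2}\log|D|$ and $|D|\leq p^{3/2}$, the right-hand side is at most $h(2\log p+\mathscr{L}_{K})$ for large $p$. \qed

\section{Proofs of the main results}

\subsection{Proof of Theorem A}
Let $S$ be the kernel of the localisation map
\[
\Sel(E/H)\longrightarrow\bigoplus_{w\mid Np}E(H_{w})/pE(H_{w}).
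\]
The summand at $w$ has dimension at most $2+[H_{w}:\Q_{p}]$ if $w\mid p$, and at most $2$ otherwise. The places above $p$ therefore contribute at most $4h$.

Let $\mathfrak{q}$ be a prime of $K$ dividing $N$, and let $t$ be its order in $\mathrm{Pic}(\OO_{K})$. As $\mathfrak{q}$ is split over $\Q$, a generator of $\mathfrak{q}^{t}$ is not rational, so $N^{t}\geq|D|/4$. There are $h/t$ places of $H$ above $\mathfrak{q}$. For large $p$ the places above $N$ then contribute at most $h$, and
\[
\dim_{\F_{p}}\Sel(E/H)\leq\dim_{\F_{p}}S+5h .
\]

The extension $H/K$ is unramified of degree prime to $p$. By Section \ref{characters}, the eigenspaces of $\Gal(H/K)$ on $S\otimes\F$ are indexed by $\mathfrak{X}$, and they embed in the corresponding spaces $S_{\psi}$. Theorems \ref{descent} and \ref{size} give
\[
\dim_{\F_{p}}S\leq\sum_{\psi\in\mathfrak{X}}\Big(8\,v\big(P(\psi)\big)+39\Big)\leq\Big(55+\frac{8\,\mathscr{L}_{K}}{\log p}\Big)\cdot h ,
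\]
which concludes the proof.

\subsection{Proof of Theorem B}
Recall that $\log p\geq\frac{2}{3}\log|D|$. If $K$ is not exceptional, then $\mathscr{L}_{K}=O(\log|D|)$ by \cite[Theorem 11.4]{MoV}, and Part 1 follows from Theorem A. In general, the class number formula gives
\[
\pi h=|D|^{1/2}L(\epsilon_{K},1);\qquad\pi h\,\mathscr{L}_{K}=|D|^{1/2}L'(\epsilon_{K},1).
\]
Partial summation yields $L(\epsilon_{K},1)=O(\log|D|)$ and $L'(\epsilon_{K},1)=O(\log^{2}|D|)$, which proves Part 2.

\subsection{Proof of Corollary C}
Fix a prime in each invertible residue class modulo $8N$. Given a large prime $p$, let $d$ be the one for which $-pd\equiv1\pmod{8N}$. Then $K=\Q(\sqrt{-pd})$ is admissible for $(E,p)$, and $|D|=O_{N}(p)$. Since $[H:\Q]$ is prime to $p$, the group $\Sel(E/\Q)$ injects into $\Sel(E/H)$. Theorem B(2) gives the result for large $p$, and the remaining primes are absorbed in $c(E)$.

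\end{document}
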